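# A proof of the Linial–Morgenstern conjecture on cycles in tournaments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linial and Morgenstern conjectured that, among tournaments with a given density of 3-cycles, the density of 4-cycles is asymptotically minimized by a random blow-up of a transitive tournament in which all parts have equal size except for one smaller part. This was known when the blow-up has at most three parts. We prove the conjecture for every density and determine all extremal tournament limits. We also prove that the same construction minimizes the density of 5-cycles, which is the case $\ell=5$ of a conjecture of Ma and Tang. The main tool is a quadrature formula for the score distribution of a tournament.

## 1. Introduction

For a tournament $T$, let $t(C_\ell,T)$ be the probability that a random map from the directed cycle $C_\ell$ to $T$ is a homomorphism. A *tournamenton* is a measurable function $W:[0,1]^2\to[0,1]$ with $W(x,y)+W(y,x)=1$. We put
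$$t(C_\ell,W)=\int W(x_1,x_2)W(x_2,x_3)\cdots W(x_\ell,x_1)\,dx_1\cdots dx_\ell .$$
The density of $C_3$ always lies in $[0,1/8]$.

For $z\in(0,1]$ write
$$k=\lfloor 1/z\rfloor,\qquad r=1-kz .$$
The map $z\mapsto kz^3+r^3$ is an increasing bijection of $(0,1]$. Define continuous functions $g_\ell$ on $[0,1/8]$ by $g_\ell(0)=0$ and
$$g_\ell\left(\frac{kz^3+r^3}{8}\right)=\frac{kz^\ell+r^\ell}{2^\ell}.$$
Take $k$ parts of relative size $z$ and one of relative size $r$. Orient the edges transitively between the parts and randomly inside them. In the limit, this *random blow-up* satisfies $t(C_\ell)=g_\ell(t(C_3))$.

Linial and Morgenstern [6, Conjecture 2.2] conjectured that every tournament satisfies $t(C_4,T)\ge g_4(t(C_3,T))-o(1)$. This is a tournament analogue of the Erdős–Rademacher problem.

### Previous results

- Linial and Morgenstern [6] proved $t(C_4)\ge 12t(C_3)^2/(1+16t(C_3))$ in the limit, and verified the conjecture for $t(C_3)\in\{0,1/32,1/8\}$.
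- Chan, Grzesik, Král' and Noel [1] proved the conjecture for $t(C_3)\ge1/72$, which is to our knowledge the largest range known. They characterized the extremal tournamentons for $t(C_3)\ge1/32$ and constructed a family attaining the conjectured value at the other densities. They also observed that their eigenvalue relaxation is too weak for four or more parts.
- Ma and Tang [7] proved $t(C_\ell)\ge g_\ell(t(C_3))$ for $\ell\not\equiv2\pmod 4$ when $t(C_3)\ge \frac18-\frac1{10\ell^2}$. They conjectured that the restriction on $t(C_3)$ is unnecessary.

For the problem of maximizing cycle densities, see [2, 3].

### New results

**Theorem 1.** *Every tournamenton $W$ satisfies*
$$t(C_4,W)\ge g_4(t(C_3,W))\qquad\text{and}\qquad t(C_5,W)\ge g_5(t(C_3,W)).$$
*Consequently, for $\ell\in\{4,5\}$, every $n$-vertex tournament $T$ satisfies $t(C_\ell,T)\ge g_\ell(t(C_3,T))-o(1)$ as $n\to\infty$.*

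Both bounds are sharp at every density. Linial and Morgenstern [6] proved the sharp upper bound $t(C_4)\le\frac23t(C_3)$. They also showed that the feasible values of $t(C_4)$ for a given $t(C_3)$ form an interval. Hence the set of limiting pairs $(t(C_3),t(C_4))$ is exactly
$$\{(s,t):\ 0\le s\le 1/8,\ \ g_4(s)\le t\le 2s/3\}.$$

Our second theorem shows that the constructions in [1, Section 5] are the only extremal ones.

**Theorem 2.** *Let $z\in(0,1]$. A tournamenton $W$ satisfies $t(C_3,W)=(kz^3+r^3)/8$ and $t(C_4,W)=(kz^4+r^4)/16$ if and only if there are a measurable partition $X_1,\dots,X_k$ of $[0,1]$ and an index $j$ such that the following hold up to null sets.*

1. *$W=1$ on $X_a\times X_b$ whenever $a>b$.*
2. *For $i\ne j$, the set $X_i$ has measure $z$, and $W=1/2$ on $X_i^2$.*
3. *The set $X_j$ has measure $z+r$, and $W(x,y)=\frac12+f(x)-f(y)$ on $X_j^2$, where $f:X_j\to[0,\frac12]$ is measurable and $\int_{X_j^2}(f(x)-f(y))^2\,dx\,dy=zr/2$.*

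### Outline

From the score distribution of $W$ we construct part sizes $w_1,\dots,w_m$ and a space of piecewise affine functions of the score (Section 3). This space carries an isometric copy of the operator of the blow-up with those part sizes. The copy need not have a nonnegative kernel, but it has the same score function as $W$. A convexity argument shows that its fourth trace is at most that of $W$ (Section 4). Section 5 treats 5-cycles, and Sections 6 and 7 deduce the two theorems.

## 2. Notation and a comparison theorem

We identify a kernel with its integral operator on $L^2[0,1]$. Functions are real-valued. Eigenvalues are taken over $\mathbb C$ and counted with algebraic multiplicity.

Let $J$ be the constant kernel $1$, and let $\mathbf 1$ be the constant function $1$. Following [1], we separate the skew-symmetric part of $W$:
$$M=2W=J+S,\qquad S(x,y)=-S(y,x),\qquad |S|\le1 .$$
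Put
$$p_\ell=\operatorname{tr}M^\ell=2^\ell t(C_\ell,W),\qquad d=S\mathbf 1,\qquad \sigma=M\mathbf 1=\mathbf 1+d .$$
We call $\sigma$ the *score function*. Skew-symmetry gives
$$\langle f,Mf\rangle=\Big(\int f\Big)^2\qquad\text{for all } f\in L^2. \tag{1}$$
For odd $j$, both $\langle\mathbf 1,S^j\mathbf 1\rangle$ and $\operatorname{tr}S^j$ vanish. Expanding $(J+S)^\ell$ therefore gives
$$p_3=1-3\|d\|^2,\qquad p_4=1-4\|d\|^2+\operatorname{tr}S^4, \tag{2}$$
$$p_5=1-5\|d\|^2+5\|Sd\|^2=5\|M\sigma\|^2-4 . \tag{3}$$
The last equality uses $M\sigma=\mathbf 1+d+Sd$. These identities hold for every bounded skew-symmetric kernel $S$, without the assumption $|S|\le1$.

A *step tournamenton* is one that is constant on each product of two parts of some finite partition of $[0,1]$. The core of the paper is the following result.

**Theorem 3.** *Let $W$ be a step tournamenton. There are positive numbers $w_1,\dots,w_m$ with sum $1$, and a finite-rank operator $M_0$ whose nonzero eigenvalues are $w_1,\dots,w_m$, such that*
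$$p_3=\sum_i w_i^3,\qquad p_4\ge\sum_i w_i^4+\tfrac13\|M-M_0\|_{\rm op}^4,\qquad p_5\ge\sum_i w_i^5 .$$

We prove it in Sections 3–5.

## 3. A quadrature formula for score distributions

A *score measure* is a nonzero, finitely supported, positive measure $\nu$ on $\mathbb R$ such that
$$\int t f(t)\,d\nu(t)\ge\Big(\int f\,d\nu\Big)^2\qquad\text{for all } f:\mathbb R\to[0,1], \tag{4}$$
with equality for $f\equiv1$. These are weighted versions of Landau's conditions [5]. Taking $f$ to be the indicator of a point shows that every atom $t$ satisfies $t\ge\nu(\{t\})>0$.

The distribution of the score function of a step tournamenton is a score measure. Indeed, for $0\le F\le 1$, the nonnegativity of $M$ and (1) give $\langle F,\sigma\rangle\ge\langle F,MF\rangle=(\int F)^2$, with equality for $F=\mathbf 1$.

It suffices to check (4) for indicators of half-lines $(-\infty,s]$. To see this, fix $a=\int f\,d\nu$. The left side of (4) is minimized by filling the atoms from left to right. This minimum is affine in $a$ between consecutive values of $\nu((-\infty,s])$, whereas $a^2$ is convex.

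**Lemma 4.** *Let $\nu$ be a score measure with at least two atoms. There are numbers $w\ge\min\operatorname{supp}\nu$ and $\theta>2w$, and a score measure $\nu'$ with fewer atoms than $\nu$, such that $\min\operatorname{supp}\nu'=\theta-2w$ and*
$$\int\varphi\,d\nu=w\varphi(w)+\int\varphi(t+2w)\,d\nu'(t) \tag{5}$$
*for every function $\varphi$ that is a polynomial of degree at most $2$ on $[\min\operatorname{supp}\nu,\theta]$.*

*Proof.* Let $t_1<t_2$ be the two smallest atoms. Let $L$ be the total mass of $\nu$. The probability measure $\nu/L$ has mean $L$ and some variance $v>0$. For $s\ge t_2$ define
$$P(s)=\int(s-t)_+\,d\nu,\qquad Q(s)=\int(s-t)_+^2\,d\nu,$$
$$a(s)=\frac{P(s)^2}{Q(s)},\qquad x(s)=s-\frac{Q(s)}{P(s)}=\frac1{P(s)}\int t\,(s-t)_+\,d\nu\ \ge t_1 .$$
At $s=t_2$ we have $x(s)=t_1\ge\nu(\{t_1\})=a(s)$. For $s$ beyond the support,
$$x(s)=L-\frac{v}{s-L},\qquad a(s)=L-\frac{Lv}{(s-L)^2+v},$$
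so $x(s)<a(s)$ for large $s$. By continuity, there is $\theta\ge t_2$ with $x(\theta)=a(\theta)$. Call this common value $w$. Then $t_1\le w<\theta$.

Put $w'=\nu((-\infty,\theta])-w$. There are at least two atoms in $(-\infty,\theta]$, so the Cauchy–Schwarz inequality is strict and gives $w'>0$. By the definition of $w$,
$$w(\theta-w)=P(\theta),\qquad w(\theta-w)^2=Q(\theta).$$
Thus $w\delta_w+w'\delta_\theta$ and $\nu|_{(-\infty,\theta]}$ give the same integrals to $1$, $\theta-t$ and $(\theta-t)^2$. Let $\nu'$ be the translate by $-2w$ of $w'\delta_\theta+\nu|_{(\theta,\infty)}$. Then (5) holds, $\nu'$ has fewer atoms than $\nu$, and its smallest atom is $\theta-2w$.

It remains to check that $\nu'$ is a score measure. Let $s\ge\theta$ and $\mu=\nu((-\infty,s])$. By (5), the half-line $(-\infty,s-2w]$ has $\nu'$-mass $\mu-w$, and
$$\int_{(-\infty,s-2w]}t\,d\nu'=\int_{(-\infty,s]}t\,d\nu-w^2-2w(\mu-w)\ge(\mu-w)^2 .$$
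Equality holds for large $s$. So $\nu'$ is a score measure. In particular, its atom $\theta-2w$ is positive. ∎

We define the *weights* $w_1,\dots,w_m$ of a score measure recursively. If $\nu$ has one atom, then $\nu=L\delta_L$, and its only weight is $L$. Otherwise we fix $w,\theta,\nu'$ as in Lemma 4, and the weights are $w$ followed by the weights of $\nu'$. The weights sum to the mass of $\nu$. Put
$$\beta_i=2(w_1+\dots+w_i),\qquad \xi_i=\beta_{i-1}+w_i=\beta_i-w_i,$$
where $\beta_0=0$. The *nodes* $\xi_i$ are the scores in the blow-up of a transitive tournament with part sizes $w_1,\dots,w_m$.

**Lemma 5.** *There are knots $\theta_0<\dots<\theta_{m-1}$, with $\theta_0=\min\operatorname{supp}\nu$ and $\theta_{m-1}=\xi_m\ge\max\operatorname{supp}\nu$, such that*
$$\beta_i<\theta_i\le\xi_{i+1}\qquad(0\le i\le m-1) \tag{6}$$
*and*
$$\int\varphi\,d\nu=\sum_{i=1}^m w_i\varphi(\xi_i) \tag{7}$$
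*for every function $\varphi$ on $[\theta_0,\theta_{m-1}]$ that is a polynomial of degree at most $2$ on each closed interval $I_i=[\theta_{i-1},\theta_i]$.*

*Proof.* For $\nu=L\delta_L$ take $\theta_0=L$. Otherwise take $\theta_0=\min\operatorname{supp}\nu$, followed by the knots of $\nu'$ translated by $2w$. Then $\theta_1=\theta$ and $0<\theta_0\le w=\xi_1$. The nodes $\xi_2,\dots,\xi_m$ are the nodes of $\nu'$ translated by $2w$. All the assertions now follow from (5) and induction. ∎

## 4. Cycles of length three and four

Fix a step tournamenton $W$, let $\nu$ be the distribution of $\sigma$, and take the weights, nodes and knots of Section 3. Here $\sum w_i=1$.

### 4.1. The comparison operator

A *spline* is a function on $[\theta_0,\theta_{m-1}]$ that is affine on each $I_i$. By (6),
$$0\le\xi_i-\theta_{i-1}<w_i<\theta_i-\xi_i\qquad(1\le i\le m-1). \tag{8}$$
The values of a spline at $\xi_i$ and $\theta_i$ determine it on $I_i$. Working downwards from $\theta_{m-1}=\xi_m$, we see that there is a unique spline with any prescribed values at the nodes. Moreover, its restriction to $[\theta_{b-1},\theta_{m-1}]$ depends only on its values at $\xi_b,\dots,\xi_m$.

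Let $u_i$ be the spline with $u_i(\xi_j)=\delta_{ij}$, and put $U_i=u_i\circ\sigma$. Formula (7) applies to products of two splines. Together with the uniqueness of interpolation, this gives
$$\langle U_i,U_j\rangle=w_i\delta_{ij},\qquad \int U_i=w_i,\qquad \sum_iU_i=\mathbf 1,\qquad \sum_i\xi_iU_i=\sigma . \tag{9}$$
Let $\varepsilon_{ij}=\operatorname{sgn}(i-j)$, so that $\sum_j\varepsilon_{ij}w_j=\xi_i-1$. Define
$$S_0(x,y)=\sum_{i,j}\varepsilon_{ij}U_i(x)U_j(y),\qquad M_0=J+S_0,\qquad E=S-S_0=M-M_0 .$$

By (9), $M_0$ vanishes on the orthogonal complement of the $U_i$, and
$$M_0U_j=w_j\Big(U_j+2\sum_{i>j}U_i\Big).$$
So the nonzero eigenvalues of $M_0$ are $w_1,\dots,w_m$.

Also $S_0\mathbf 1=\sum_i(\xi_i-1)U_i=d$, that is, $E\mathbf 1=0$. Applying (2) to both $S$ and $S_0$ gives
$$p_3=\sum_iw_i^3,\qquad p_4-\sum_iw_i^4=\operatorname{tr}S^4-\operatorname{tr}S_0^4 . \tag{10}$$
We shall bound the last difference by showing that its linear term $4\operatorname{tr}(S_0^3E)$ is nonnegative.

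Let $\tau_a$ be the spline with $\tau_a(\xi_i)=\varepsilon_{ia}$ for all $i$. Then
$$\sum_aw_a\tau_a(t)=t-1, \tag{11}$$
because both sides are splines and they agree at the nodes. Define the skew-symmetric function
$$\Gamma(s,t)=\sum_{a,c}w_aw_c\,\varepsilon_{ac}\,\tau_a(s)\tau_c(t).$$
We have
$$S_0(x,y)=\sum_a\tau_a(\sigma(x))U_a(y)=-\sum_cU_c(x)\tau_c(\sigma(y))$$
and $\langle U_a,S_0U_c\rangle=w_aw_c\varepsilon_{ac}$. Hence the operator $S_0^3$ has kernel
$$S_0^3(x,y)=-\Gamma(\sigma(x),\sigma(y)). \tag{12}$$

### 4.2. A triangle inequality at the knots

**Lemma 6.** *For $0\le i<b\le m-1$,*
$$\Gamma(\theta_b,\theta_i)\le\Gamma(\theta_b,\theta_{b-1})+\Gamma(\theta_{b-1},\theta_i).$$

*Proof.* The case $b=1$ is trivial, so fix $b\ge2$. Consider the spline
$$\chi(t)=\frac{\Gamma(\theta_b,t)-\Gamma(\theta_{b-1},t)}{\theta_b-\theta_{b-1}} .$$
We must show that $\chi(\theta_i)\le\chi(\theta_{b-1})$ for all $i\le b-1$. Skew-symmetry of $\Gamma$ gives $\chi(\theta_b)=\chi(\theta_{b-1})$, so $\chi$ is constant on $I_b$.

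*Step 1: the values of $\chi$ at the nodes.* Let $v_a$ be $w_a$ times the slope of $\tau_a$ on $I_b$. By (11), $\sum_av_a=1$. For $a<b$, the spline $\tau_a$ equals $1$ at $\xi_b,\dots,\xi_m$. It therefore equals $1$ on $I_b$, and $v_a=0$. In the same way $\tau_b(\theta_b)=1$. Since $\tau_b(\xi_b)=0$, (8) gives
$$v_b=\frac{w_b}{\theta_b-\xi_b}<1 .$$

Put $\gamma_c=1-\sum_av_a\varepsilon_{ac}$. Then $\gamma_c=0$ for $c<b$, and $\gamma_b=v_b$. By (11),
$$\chi(t)=\sum_cw_c(1-\gamma_c)\tau_c(t)=t-1-\sum_{c\ge b}w_c\gamma_c\tau_c(t).$$
With $C=\sum_cw_c\gamma_c-1$, it follows that
$$\chi(\xi_j)=\xi_j+C\quad(j<b),\qquad \chi(\xi_b)=\xi_b-w_bv_b+C. \tag{13}$$
Since $\xi_b-w_bv_b>\beta_{b-1}>\xi_{b-1}$, we obtain
$$\chi(\theta_{b-1})=\chi(\xi_b)>\chi(\xi_{b-1}).$$
Thus $\chi$ is increasing on $I_{b-1}$.

*Step 2: the values of $\chi$ at the knots.* Let $e(t)=\chi(t)-t-C$. For $1\le j\le b-1$, the function $e$ is affine on $I_j$ and vanishes at $\xi_j$, by (13). By (8), $\xi_j$ lies in the left half of $I_j$. Hence
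$$e(\theta_{j-1})\,e(\theta_j)\le0,\qquad |e(\theta_{j-1})|\le|e(\theta_j)| . \tag{14}$$
Consequently, if $j\le b-1$ and $e(\theta_j)\ge0$, then for every $i\le j$,
$$\chi(\theta_i)=\theta_i+C+e(\theta_i)\le\theta_j+C+e(\theta_j)=\chi(\theta_j). \tag{15}$$

If $e(\theta_{b-1})\ge0$, then (15) with $j=b-1$ finishes the proof. Otherwise $e(\theta_{b-2})\ge0$ by (14). Then (15) with $j=b-2$, together with Step 1, gives $\chi(\theta_i)\le\chi(\theta_{b-2})\le\chi(\theta_{b-1})$ for all $i\le b-2$. ∎

### 4.3. The linear term

**Lemma 7.** $\operatorname{tr}(S_0^3E)\ge0$.

*Proof.* Let $\phi$ be a spline with $\phi(\theta_b)-\phi(\theta_{b-1})=\Gamma(\theta_b,\theta_{b-1})$ for all $b$. Put
$$R(s,t)=\phi(s)-\phi(t)-\Gamma(s,t).$$
The function $R$ is skew-symmetric and is a spline in each variable. We have $R(\theta_j,\theta_i)=0$ for $|i-j|\le1$. By Lemma 6 and induction on $j$, we have $R(\theta_j,\theta_i)\ge0$ for $j\ge i$.

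For $0\le i\le m-1$, let $h_i$ be the spline with $h_i(\theta_j)=\delta_{ij}$, and let $H_i=h_i\circ\sigma$. These functions are nonnegative, and
$$R(s,t)=\sum_{i,j}R(\theta_j,\theta_i)h_j(s)h_i(t).$$
Since $E$ is skew-symmetric and $E\mathbf 1=0$, the terms involving $\phi$ integrate to zero against $E$. So (12) gives
$$
\begin{aligned}
\operatorname{tr}(S_0^3E)&=\iint\Gamma(\sigma(x),\sigma(y))E(x,y)\,dx\,dy\\
&=-\iint R(\sigma(x),\sigma(y))E(x,y)\,dx\,dy
=-2\sum_{j\ge i+2}R(\theta_j,\theta_i)\,\langle H_j,EH_i\rangle .
\end{aligned}
$$

It remains to show that $\langle H_j,EH_i\rangle\le0$ for $j\ge i+2$. By (7), $\langle H_j,U_a\rangle=w_ah_j(\xi_a)$. If $h_j(\xi_a)h_i(\xi_c)\ne0$, then $\xi_a>\theta_{j-1}\ge\theta_{i+1}>\xi_c$, so $\varepsilon_{ac}=1$. Therefore
$$\langle H_j,S_0H_i\rangle=\sum_{a,c}w_ah_j(\xi_a)\,w_ch_i(\xi_c)=\int H_j\int H_i\ \ge\ \langle H_j,SH_i\rangle,$$
where the last step uses $S\le1$. ∎

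### 4.4. Convexity

Let $\|\cdot\|_2$ denote the Hilbert–Schmidt norm, and put $A=S_0E+ES_0$. Since $ES_0$ is the adjoint of $S_0E$, the operator $A$ is symmetric and $\|A\|_2\le2\|S_0E\|_2$. Expanding $(S_0+E)^4$ gives
$$
\begin{aligned}
\operatorname{tr}S^4-\operatorname{tr}S_0^4-4\operatorname{tr}(S_0^3E)
&=\|A\|_2^2+2\|S_0E\|_2^2+2\operatorname{tr}(AE^2)+\|E^2\|_2^2\\
&\ge\tfrac32\|A\|_2^2-2\|A\|_2\|E^2\|_2+\|E^2\|_2^2\\
&\ge\tfrac13\|E^2\|_2^2\ \ge\ \tfrac13\|E\|_{\rm op}^4 .
\end{aligned}
$$
Together with (10) and Lemma 7, this proves the assertions of Theorem 3 about $p_3$ and $p_4$.

## 5. Cycles of length five

By (3), we need a lower bound on $\|M\sigma\|$. We obtain it by testing $M\sigma$ against a convex function of $\sigma$.

Let $\mathcal P$ be the space of continuous piecewise affine functions on $[0,\infty)$ with finitely many pieces. It has a basis consisting of $1$, $t$, and the functions $e_s(t)=(s-t)_+$ for $s>0$. A member of $\mathcal P$ is convex exactly when all the coefficients of the $e_s$ are nonnegative.

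For a score measure $\nu$ of mass $L$, define a linear functional $Z_\nu$ on $\mathcal P$ by
$$Z_\nu(1)=2L^3-\int t^2d\nu,\qquad Z_\nu(t)=L^4,\qquad Z_\nu(e_s)=s\int te_s\,d\nu-\Big(\int e_s\,d\nu\Big)^2 .$$
It has the following properties.

- (a) $Z_\nu(e_s)\ge0$. This is (4) applied to $e_s/s$.
- (b) $Z_\nu(e_s)=0$ for $s\le\min\operatorname{supp}\nu$.
- (c) $Z_\nu(e_s)=sZ_\nu(1)-Z_\nu(t)$ for $s\ge\max\operatorname{supp}\nu$. This follows from $\int t\,d\nu=L^2$.

Put
$$F_\nu(\psi)=10Z_\nu(\psi)-5\int\psi^2d\nu-4L^5 .$$

**Lemma 8.** *If $\nu$ is the score distribution of a step tournamenton and $\psi\in\mathcal P$ is convex, then $p_5\ge F_\nu(\psi)$.*

*Proof.* Here $L=1$. We have $\langle\mathbf 1,M\sigma\rangle=\langle2-\sigma,\sigma\rangle=Z_\nu(1)$ and $\langle\sigma,M\sigma\rangle=1=Z_\nu(t)$. For $f=e_s\circ\sigma$, write $\sigma=s\mathbf 1-f+(\sigma-s)_+$. By (1) and $M\ge0$,
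$$\langle f,M\sigma\rangle=s\langle f,\sigma\rangle-\Big(\int f\Big)^2+\langle f,M(\sigma-s)_+\rangle\ge Z_\nu(e_s).$$
Hence $\langle\psi\circ\sigma,M\sigma\rangle\ge Z_\nu(\psi)$. Expanding $\|M\sigma-\psi\circ\sigma\|^2\ge0$ gives $\|M\sigma\|^2\ge2Z_\nu(\psi)-\int\psi^2d\nu$. Now apply (3). ∎

**Lemma 9.** *For every score measure $\nu$ with weights $w_1,\dots,w_m$, there is a convex $\psi\in\mathcal P$ with $\psi\ge0$, $\psi(0)=0$ and $F_\nu(\psi)\ge\sum_iw_i^5$.*

*Proof.* We use induction on $m$. If $\nu=L\delta_L$, then $\psi(t)=Lt$ gives $F_\nu(\psi)=L^5$.

Otherwise let $w=w_1$, $\theta$ and $\nu'$ be as in Lemma 4. Write
$$L'=L-w,\qquad \eta=\theta-2w>0,\qquad \lambda(t)=2w(t+w),\qquad \varphi^+(t)=\varphi(t+2w).$$

*Step 1: a recursion for $Z_\nu$.* We claim that if $\varphi\in\mathcal P$ is affine on $[0,\theta]$, then
$$Z_\nu(\varphi)=w^3\varphi(w)+Z_{\nu'}(\varphi^+)+\int\lambda\varphi^+\,d\nu' . \tag{16}$$
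By linearity and (c), it suffices to check this for $\varphi=e_{s+2w}$ with $s\ge\eta$. Put $P=\int e_s\,d\nu'$ and $O=\int te_s\,d\nu'$. By (5),
$$
\begin{aligned}
Z_\nu(e_{s+2w})&=(s+2w)\big(w^2(s+w)+O+2wP\big)-\big(w(s+w)+P\big)^2\\
&=w^3(s+w)+(sO-P^2)+(2wO+2w^2P).
\end{aligned}
$$
This is (16).

*Step 2: extending the test function.* Let $\psi_1$ be the function given by induction for $\nu'$. Define $\varphi\in\mathcal P$ by requiring that

- $\varphi^+=\psi_1+\lambda$ on $[\eta,\infty)$,
- $\varphi$ is affine on $[0,\theta]$, and
- $\varphi(w)=w^2$.

By (b), $Z_{\nu'}(\varphi^+)=Z_{\nu'}(\psi_1+\lambda)$. So (5) and (16) give
$$2Z_\nu(\varphi)-\int\varphi^2d\nu=w^5+\Big(2Z_{\nu'}(\psi_1)-\int\psi_1^2d\nu'\Big)+\Big(2Z_{\nu'}(\lambda)+\int\lambda^2d\nu'\Big).$$
In the last bracket the second moment of $\nu'$ cancels, leaving
$$4wL'^4+8w^2L'^3+8w^3L'^2+4w^4L'=\tfrac45\,(L^5-L'^5-w^5).$$
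It follows that
$$F_\nu(\varphi)=w^5+F_{\nu'}(\psi_1)\ge\sum_iw_i^5 .$$

*Step 3: convexity and truncation.* The slope of $\varphi$ on $[0,\theta]$ is
$$c=\frac{w\cdot w+\eta\,\big(2w+\psi_1(\eta)/\eta\big)}{w+\eta}.$$
Since $\psi_1\ge0$, we have $w<c\le2w+\psi_1(\eta)/\eta$. Since $\psi_1$ is convex and $\psi_1(0)=0$, this upper bound is at most the right slope of $\varphi$ at $\theta$. Hence $\varphi$ is convex and increasing. It vanishes at $s_0=w-w^2/c\in(0,w)$.

Put $\psi=\max(\varphi,0)=\varphi+ce_{s_0}$. This function is convex and nonnegative, and $\psi(0)=0$. By (a), $Z_\nu(\psi)\ge Z_\nu(\varphi)$. Also $\psi^2\le\varphi^2$. Thus $F_\nu(\psi)\ge F_\nu(\varphi)$. ∎

Lemmas 8 and 9 give $p_5\ge\sum_iw_i^5$. This completes the proof of Theorem 3.

## 6. Proof of Theorem 1

For probability vectors, the inequality in the next lemma is due to Linial and Morgenstern [6] when $\ell=4$, and to Ma and Tang [7] in general. We give a short proof that includes the equality case we need.

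**Lemma 10.** *Let $\ell>3$ and $z\in(0,1]$. Suppose that $w_1\ge w_2\ge\dots\ge0$, $\sum w_i\le1$ and $\sum w_i^3=kz^3+r^3$. Then $\sum w_i^\ell\ge kz^\ell+r^\ell$. Equality holds only for the sequence $(z,\dots,z,r,0,\dots)$ with $k$ entries equal to $z$.*

*Proof.* For $t>0$ let $N(t)=\#\{i:w_i>t\}$. Let $N_*$ be the same function for $(z,\dots,z,r)$. Then $\sum w_i^j=j\int_0^\infty t^{j-1}N(t)\,dt$.

On $(0,z)$ the function $N_*$ takes only the values $k+1$ and $k$, and on $[z,\infty)$ it vanishes. If $N(t)<N_*(t)$ for some $t<z$, then $N\le k\le N_*$ on $[t,z)$. So there is $a\in[0,z]$ such that $N-N_*$ is nonnegative on $(0,a)$, nonpositive on $(a,z)$, and nonnegative on $(z,\infty)$.

Let $s\mapsto As-B$ be the secant of the strictly convex function $s^{(\ell-1)/2}$ at $s=a^2$ and $s=z^2$, or its tangent if $a=z$. Then $q(t)=t^{\ell-1}-At^2+B$ is negative on $(a,z)$ and positive on $(0,a)\cup(z,\infty)$. Also $B=q(0)\ge0$. Therefore
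$$0\le\int_0^\infty q\,(N-N_*)\,dt=\frac1\ell\Big(\sum w_i^\ell-kz^\ell-r^\ell\Big)+B\Big(\sum w_i-1\Big).$$
The last term is nonpositive, which proves the inequality. Equality forces $N=N_*$ almost everywhere. ∎

*Proof of Theorem 1.* The case $p_3=0$ is trivial, so write $p_3=kz^3+r^3$.

Let $W_n$ be the step tournamenton obtained by averaging $W$ over dyadic squares of side $2^{-n}$. Then $W_n\to W$ in $L^2$. In particular, the cycle densities converge, and $2W_n\to M$ in operator norm.

Apply Theorem 3 to $W_n$. This gives an operator $M_{0,n}$ and weights, which we sort as $w^{(n)}_1\ge w^{(n)}_2\ge\cdots$ and pad with zeros. Pass to a subsequence along which $w_i^{(n)}\to w_i$ for every $i$. Then $\sum w_i\le1$. Since $w_i^{(n)}\le1/i$, the sums of third, fourth and fifth powers converge by dominated convergence. Hence
$$p_3=\sum w_i^3,\qquad p_4\ge\sum w_i^4+\tfrac13\limsup_n\|M-M_{0,n}\|_{\rm op}^4,\qquad p_5\ge\sum w_i^5 . \tag{17}$$
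Lemma 10 now gives $p_\ell\ge kz^\ell+r^\ell$ for $\ell=4,5$, as required.

Finally, an $n$-vertex tournament $T$ defines a step tournamenton $W_T$, equal to $1/2$ on the diagonal squares, with $t(C_\ell,W_T)=t(C_\ell,T)+O(1/n)$. The statement for tournaments follows from the uniform continuity of $g_\ell$. ∎

## 7. Proof of Theorem 2

For a set $X\subseteq[0,1]$ of measure $|X|>0$, let $M_X$, $S_X$ and $J_X$ be the operators on $L^2(X)$ given by the restricted kernels.

We begin with a computation. Suppose that $W(x,y)=\frac12+f(x)-f(y)$ on $X^2$ with $f$ nonconstant, and let $f_0$ be $f$ minus its mean. Then $M_X$ vanishes on the orthogonal complement of $\mathbf 1_X$ and $f_0$, and
$$M_X\mathbf 1_X=|X|(\mathbf 1_X+2f_0),\qquad M_Xf_0=-2\|f_0\|^2\,\mathbf 1_X .$$
Its two nonzero eigenvalues therefore have
$$\text{sum } |X|\qquad\text{and product }\ 4|X|\,\|f_0\|^2=2\int_{X^2}(f(x)-f(y))^2\,dx\,dy. \tag{18}$$
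For constant $f$, the same formulas hold with the eigenvalues $|X|$ and $0$.

**Sufficiency.** Under condition 1, every directed cycle lies inside a single part. By (18), the part $X_j$ contributes $z^\ell+r^\ell$ to $p_\ell$, and each other part contributes $z^\ell$.

**Necessity.** Suppose that $p_3=kz^3+r^3$ and $p_4=kz^4+r^4$.

*Step 1: the spectrum.* By (17) and Lemma 10, the limiting weights are $(z,\dots,z,r,0,\dots)$, and $M_{0,n}\to M$ in operator norm. The nonzero eigenvalues of a compact operator, with their algebraic multiplicities, vary continuously in the operator norm [4, Chapter IV, §3]. So the nonzero eigenvalues of $M$ are $z$, with multiplicity $k$, and $r$, with multiplicity one if $r>0$. Call this multiset $\Lambda$.

*Step 2: tight sets.* Suppose that the nonzero eigenvalues of $M_X$ form a sub-multiset of $\Lambda$. Let $V_X$ be the sum of the corresponding generalized eigenspaces, and let $(f_i)$ be a real orthonormal basis of $V_X$. By (1) and Bessel's inequality, the sum of these eigenvalues is
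$$\sum_i\langle f_i,M_Xf_i\rangle=\sum_i\langle f_i,\mathbf 1_X\rangle^2\le|X| . \tag{19}$$
Call $X$ *tight* if equality holds, or equivalently if $\mathbf 1_X\in V_X$. By Step 1, $[0,1]$ is tight.

If $X$ is tight, then $V_X$ is invariant under $M_X$ and $J_X$, and hence under $S_X$. So $V_X^\perp$ is also invariant under $S_X$, and $M_X=S_X$ on $V_X^\perp$. This restriction is compact and skew-adjoint, and it has no nonzero eigenvalue. Therefore
$$M_X=S_X=0\quad\text{on }V_X^\perp . \tag{20}$$

*Step 3: splitting a tight set.* We use a Perron–Frobenius argument. Let $X$ be tight, and suppose that $z$ has multiplicity $q\ge2$ in $M_X$.

By (1), every real eigenfunction $f$ for $z$ satisfies $(\int f)^2=z\|f\|^2>0$. So the eigenspace is one-dimensional, and $z$ has a single Jordan block, of size $q$. By (20) and $r<z$, the limit
$$K=\lim_{n\to\infty}\frac{M_X^n}{n^{q-1}z^n}$$
exists, and it satisfies $K\ne0$, $K^2=0$ and $M_XK=zK$. It maps nonnegative functions to nonnegative functions.

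Choose $f\ge0$ with $\rho=Kf\ne0$. Then $\rho\ge0$, $M_X\rho=z\rho$ and $K\rho=0$. If $\rho$ were positive almost everywhere, then every nonnegative $h\in L^2(X)$ would satisfy $Kh=\lim_nK\min(h,n\rho)=0$, contradicting $K\neq 0$. So $A=\{\rho=0\}$ and $B=\{\rho>0\}$ both have positive measure.

The equation $M_X\rho=z\rho$ gives $W=0$ almost everywhere on $A\times B$. Thus $M_X$ is block triangular, and its nonzero eigenvalues are those of $M_A$ together with those of $M_B$. Their total is $|A|+|B|$, so by (19) both $A$ and $B$ are tight.

*Step 4: the parts.* Apply Step 3 repeatedly. Every tight set carries at least one element of $\Lambda$, so the process stops. We obtain an ordered partition of $[0,1]$ into tight sets, with $W=1$ from later parts to earlier parts. Each part has nonzero spectrum $\{z\}$, $\{r\}$ or $\{z,r\}$. If a part with spectrum $\{r\}$ occurs, merge it with an adjacent part; the union is tight. There are now exactly $k$ parts, and condition 1 holds.

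If a part $X$ has spectrum $\{z\}$, then $|X|=z$ and $V_X$ is spanned by $\mathbf 1_X$. By skew-symmetry and (20), $S_X=0$, so $W=1/2$ on $X^2$. When $r=0$ this finishes the proof, with any $j$ and $f=0$.

When $r>0$, exactly one part $X_j$ has spectrum $\{z,r\}$, and its measure is $z+r$. The space $V_{X_j}$ is two-dimensional and contains $\mathbf 1_{X_j}$. By skew-symmetry and (20), $S(x,y)=2(f(x)-f(y))$ on $X_j^2$ for some $f\in V_{X_j}$. Since $|S|\le1$, we may add a constant to $f$ so that $0\le f\le\frac12$ almost everywhere. Finally, (18) gives $\int_{X_j^2}(f(x)-f(y))^2\,dx\,dy=zr/2$. ∎

The conjecture of Ma and Tang for $\ell\ge7$ is not addressed by these arguments.
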